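\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmI}{Theorem I}
\newtheorem*{thmII}{Theorem II}
\newtheorem*{thmIII}{Theorem III}
\newtheorem*{thmIV}{Theorem IV}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{remark}
\newtheorem*{notation}{Notation}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_l}
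\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Eis}{\mathrm{Eis}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\CH}{\mathrm{CH}}

\title[A Gross-Zagier formula without Shimura curves]{Cycles of Saito-Kurokawa type over totally real fields and a Gross-Zagier formula without Shimura curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F\ne\Q$ be a totally real field. To an everywhere unramified Hilbert eigenform over $F$ with trivial character and all weights at least $4$, we attach an explicit algebraic cycle over the Hilbert-Siegel variety of genus $2$. When the central $L$-value vanishes, the Saito-Kurokawa component of this cycle is homologically trivial, and its height against a boundary cycle is the central derivative. Hence a simple zero yields a cycle of infinite order. This includes fields of even degree, where the form occurs on no Shimura curve and has no Heegner cycles. The same results are proved in genus $2n$ for everywhere unramified representations of $\GL_{2n}$ of symplectic type, under a spacing condition on the weights.
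\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

According to Beilinson and Bloch, a central zero of the $L$-function of a motive should be accounted for by a homologically trivial algebraic cycle of infinite order. For simple zeros, the model result is the formula of Gross-Zagier \cite{GZ86}. It has been extended to higher weights and totally real fields by Zhang \cite{Zha97,Zha01}, Yuan-Zhang-Zhang \cite{YZZ13} and recently Liu \cite{Liu26}, and to unitary groups of higher rank by Li-Liu \cite{LL21}. For a Hilbert modular form, the cycles in these formulas lie over a Shimura curve. This leaves out a basic case:

\begin{fact}
Let $F$ be a totally real field of even degree, and $f$ a Hilbert eigenform over $F$ which is unramified at every finite place. A quaternion algebra over $F$ that splits at exactly one real place must ramify at some finite place. Hence, by the Jacquet-Langlands correspondence, $f$ occurs on no Shimura curve over $F$.
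\end{fact}

If such an $f$ has trivial character and weights $(2k_v)_v$, its root number is $(-1)^{\sum k_v}$, so that central zeros abound. As far as we know, no algebraic cycle has been related to the central derivative in this case. For the analogous problem in weight $2$, there is a conjectural analytic construction due to Darmon-Logan \cite{DL03}.

\vspace*{2mm}
A different approach to central zeros goes through the Saito-Kurokawa lifting. By deforming it $p$-adically, Skinner-Urban obtained the following:

\begin{fact}[\cite{SU06}]
Let $f$ be an elliptic newform of weight $2k$, trivial character and level prime to $p$, which is ordinary at $p$. If $L(s,f)$ vanishes to odd order at $s=k$, then the Bloch-Kato Selmer group $H^1_f(\Q,V_f(k))$ is non-zero.
\end{fact}

Kawamura \cite{Kaw10} constructed $p$-adic families of the liftings of Ikeda \cite{Ike01} in every even genus, and suggested that liftings over totally real fields should have similar arithmetic applications. Deformation arguments produce Galois cohomology classes, but no cycles. A geometric counterpart had been proposed by Harder \cite{Har93}. He conjectured that a zero of odd order is reflected in a non-split extension in the Eisenstein cohomology of the Siegel threefold over $\Q$. See Bajpai-Cavicchi \cite{BC22} for the analogue on Picard surfaces, and \cite{CKP26} for the realization of one such extension by a boundary cycle.

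\vspace*{2mm}
In this article we develop Harder's idea over totally real fields, in every even genus. Let $F$ be totally real of degree $d\ge2$, and $\tau$ a unitary cuspidal automorphic representation of $\GL_{2n}(\A_F)$ satisfying the following conditions:
\begin{itemize}
\item[(A1)] $\tau$ is unramified at every finite place;
\item[(A2)] $\tau$ is of symplectic type, that is, $L(s,\tau,\wedge^2)$ has a pole at $s=1$;
\item[(A3)] for each real place $v$, the parameter of $\tau_v$ is $\bigoplus_{i=1}^n\mathrm{Ind}_{\C^\times}^{W_\R}(z/\bar z)^{p_{v,i}}$, where $p_{v,i}\in\frac12+\Z$, $p_{v,i}-p_{v,i+1}\ge2$ and $p_{v,n}\ge\frac32$.
\end{itemize}
For $n=1$, these are the everywhere unramified Hilbert eigenforms with trivial character and weights $2k_v=2p_{v,1}+1\ge4$.

Let $X$ and $Y$ be the Hilbert-Siegel varieties of level one over $\Q$ attached to $F$, of genus $2n$ and $n$ respectively, and $\iota:Y\times Y\to X$ the product map. Let $\T$ be the spherical Hecke algebra of $\Sp_{4n}$ over $F$, and $\m\subset\T$ the maximal ideal whose standard $L$-function has the Saito-Kurokawa shape
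\[
\zeta_F(s)\,L(s+\tfrac12,\tau)\,L(s-\tfrac12,\tau).
\]
In \S\S2.1 we attach to $\tau_\infty$ a fibre power $\mathcal A$ of the universal abelian scheme over $X$, and a cycle $W$ on $\mathcal A$. It lies over $\iota(C\times Y)$, where $C$ is the divisor of a modular form on $Y$, and along the fibres it is a polynomial in divisor classes. Our main result is as follows:

\begin{thm}\label{main}
Suppose that $\tau$ satisfies {\rm (A1)--(A3)} and $L(\frac12,\tau)=0$. Then we have
\begin{enumerate}[\upshape (i)]
\item The $\m$-component of the cohomology class of $W$ is zero.
\item Let $Z$ be the boundary cycle attached to $\tau$ in Definition \ref{defZ}. The local heights of $Z$ and $W$ vanish at all finite places, and
\[
\langle Z,W\rangle=c_\infty\cdot L'(\tfrac12,\tau),
\]
where $c_\infty\ne0$ depends only on $F$ and on archimedean data.
\item If $L'(\frac12,\tau)\ne0$, then $Z\ne0$, and $tW\ne0$ in $\CH(\mathcal A)\otimes\C$ for every $t\in\T\setminus\m$. In particular, the group of homologically trivial cycle classes on $\mathcal A$ has non-zero localization at $\m$.
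\end{enumerate}
\end{thm}

Note that (iii) holds on the open variety $\mathcal A$, that is, modulo all cycles on the boundary. Since simple zeros do occur (cf. \S\S5.1), we obtain an unconditional result in the situation of Fact 1.1:

\begin{cor}\label{cor}
Over every totally real field of even degree there are infinitely many Hilbert eigenforms which occur on no Shimura curve, whose $L$-functions have a simple central zero, and for which the conclusion of Theorem \ref{main} {\rm (iii)} holds.
\end{cor}

The proof runs as follows. An Eisenstein series induced from $\tau$ serves as a Green form for $Z$. By Stokes' formula, its integral over $W$ is the sum of a period over $\Sp_{2n}\times\Sp_{2n}$ and a contribution from the cusps. The period vanishes, by an unfolding which goes back to Ginzburg-Rallis-Soudry \cite{GRS99}. The contribution from the cusps is the derivative of the Friedberg-Jacquet integral (cf. Theorem \ref{arch}). The assumption $d\ge2$ excludes Kummer extensions from the boundary in the relevant degree (cf. Lemma \ref{bdry}). This makes $Z$ canonical, and allows us to work on the open variety.

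\begin{rem}
The Abel-Jacobi class of the $\m$-component of $W$ has coefficients in a cohomology group of $X$ of degree $2dn^2+1$. The formulas of Arthur and Kottwitz predict that this group is the motive of $\tau$ restricted from $F$ to $\Q$. We check this on Frobenius eigenvalues in \S\S5.2, but we do not construct a correspondence with any other model of that motive. We do not prove that the Abel-Jacobi class is non-zero. Weight $2$ is excluded by (A3), and we do not treat ramified $\tau$.
\end{rem}

\begin{notation}
Let $\mathcal O$, $\mathfrak d$ and $\A$ be the ring of integers, the different and the adele ring of $F$. Automorphic $L$-functions are unitarily normalized and have no archimedean factors.

Let $B_1,B_2$ be two copies of the standard symplectic space $F^{2n}$, with standard Lagrangians $\Lambda_j$ and lattices $\mathcal O^n\oplus(\mathfrak d^{-1})^n$. Put $B=B_1\oplus B_2$, $\Lambda=\Lambda_1\oplus\Lambda_2$ and
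\[
G=\Sp(B)\supset H=\Sp(B_1)\times\Sp(B_2).
\]
Let $K=K_\infty K_f\subset G(\A)$ be the maximal compact subgroup given by these lattices and the standard $K_\infty$. Let $P=MU$ be the stabilizer of $\Lambda$, so that $M=\GL_{2n}$. A subscript $H$ denotes the intersection with $H$; thus $M_H=\GL_n\times\GL_n$. By the Iwasawa decomposition, $|\det|_\A$ on $M(\A)$ extends to a function $y$ on $G(\A)$. We define $y_1,y_2$ on $H(\A)$ in the same way, so that $y=y_1y_2$ there.

The varieties $X$ and $Y$ classify principally polarized abelian varieties of dimension $2nd$ and $nd$ with a symmetric action of $\mathcal O$, and $X(\C)=G(F)\backslash G(\A)/K$. As usual, we add an auxiliary level structure when necessary and take invariants under the resulting finite group. Put
\[
D=\dim X=dn(2n+1),\qquad r=\dim(Y\times Y)=dn(n+1),\qquad b=D-r=dn^2.
\]
We write $X^*,Y^*$ for the minimal compactifications. A \emph{cusp} always means a zero-dimensional boundary stratum.

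The algebra $\T$ has complex coefficients. For $N\ge1$, let $\T^{(N)}$ be its subalgebra away from $N$, and $\m^{(N)}=\m\cap\T^{(N)}$. For each prime $l$ we fix an isomorphism $\C\simeq\Ql$.
\end{notation}

\section{Preliminaries}

From now until the end of \S4, we assume (A1)--(A3) and $L(\frac12,\tau)=0$.

\subsection{The cycle $W$}

Put $\mu_{v,i}=p_{v,i}-2(n-i)-\frac32$ and $\mu=\sum_{v,i}\mu_{v,i}$. By (A3) we have $\mu_{v,1}\ge\dots\ge\mu_{v,n}\ge0$. Let $V_v$ be the irreducible representation of $\Sp_{4n}(\C)$ with highest weight $(\mu_{v,1},\mu_{v,1},\dots,\mu_{v,n},\mu_{v,n})$, and $V=\bigotimes_vV_v$. The infinitesimal character of $V_v$ is
\[
(p_{v,1}+\tfrac12,\ p_{v,1}-\tfrac12,\ \dots,\ p_{v,n}+\tfrac12,\ p_{v,n}-\tfrac12).
\]

Let $\fu=\bigoplus_v\fu_v$ be the complexified Lie algebra of $U(F_\infty)$, so that $\fu_v=\mathrm{Sym}^2\Lambda_v$. By Kostant's theorem, $H^\bullet(\fu_v,V_v)$ is a sum of irreducible representations of $M$, indexed by the sign changes of the above vector, and each of them is realized on a space of cocycles. Changing the signs of the entries $p_{v,i}+\frac12$ gives a component $E_v$ in degree $n(n+1)$. Changing those of the entries $p_{v,i}-\frac12$ gives a component $E_v^-$ in degree $n^2$. Both lie in $\wedge^\bullet\fu_v^*\otimes V_v^0$, where $V_v^0$ is the subspace fixed by the centre of $M$. Moreover, $E_v\otimes\det^{n+1}$ has the same infinitesimal character as $\tau_v$. Put $E=\bigotimes E_v\subset\wedge^r\fu^*\otimes V$ and $E^-=\bigotimes E_v^-$.

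\begin{lem}\label{alg}
There is an $H$-invariant linear form $\nu$ on $V$ such that the map $E\to\wedge^r\fu_H^*$, given by restriction and by $\nu$, is non-zero.
\end{lem}

\begin{proof}
We work at one place and drop $v$. Put $\mu_{n+1}=0$. Then $V$ is the Cartan component of $\bigotimes_j(\wedge^{2j}B)^{\otimes(\mu_j-\mu_{j+1})}$. Let $\psi\in\wedge^2B^*$ be the symplectic form of $B_1$, extended by zero on $B_2$, and let $\nu$ be the restriction of $\bigotimes_j(\psi^j)^{\otimes(\mu_j-\mu_{j+1})}$ to $V$.

Take bases $(e_i)$ of $\Lambda_1$ and $(e_i')$ of $\Lambda_2$, with dual bases $(f_i)$ and $(f_i')$ of the opposite Lagrangians. Put
\[
a_i=e_i+e_i',\qquad a_i'=e_i-e_i',\qquad a_i^*=\tfrac12(f_i-f_i').
\]
With respect to the basis $(a_i,a_i')$ of $\Lambda$, Kostant's extreme vector of $E$ is $\xi\otimes x$. Here $x\in V$ is the highest weight vector for the isotropic flag $(a_1^*,a_1,\dots,a_n^*,a_n)$, and $\xi$ is the exterior product of the coordinates on $\mathrm{Sym}^2\Lambda$ attached to the monomials $a_i'a_j'$ and $a_i'a_j$ with $i\le j$.

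The space $\fu_H$ has the basis $a_ia_j+a_i'a_j'$, $a_i'a_j+a_j'a_i$ ($i\le j$), which is dual to these coordinates up to scalars. Hence $\xi$ is non-zero on $\fu_H$. Next, $\psi$ vanishes on the span of the $a_i$ and on that of the $a_i^*$, and $\psi(a_i,a_j^*)=\frac12\delta_{ij}$. Hence $\psi^j(a_1^*\wedge a_1\wedge\dots\wedge a_j^*\wedge a_j)\ne0$ for all $j$, and so $\nu(x)\ne0$.
\end{proof}

Let $\pi:\mathcal A\to X$ be the $\mu$-th fibre power of the universal abelian scheme, and $\V=R^{2\mu}\pi_*\Q(\mu)$. It has weight zero, and the local system $V$ is a direct summand of $\V\otimes\C$. We extend $\nu$ by zero on a complement.

By the first fundamental theorem for symplectic groups, the $H$-invariants in the cohomology of a fibre of $\iota^*\mathcal A$ are generated in degree $2$. In degree $2$ they are spanned by the classes of symmetric rigidified line bundles defined over $\Q$, namely pullbacks of the Poincar\'e bundles of the two factors. Hence the linear form $\nu$ is given by integration over a $\C$-linear combination of products of such divisor classes. We denote this relative cycle on $\iota^*\mathcal A$ by $\nu$ as well. It has relative dimension $\mu$.

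Let $\mathcal L$ be the determinant of the Hodge bundle on $Y^*$. It is ample, and it is pulled back from the minimal compactification $A^*_{nd}$ of the Siegel moduli space over $\Z$ (cf. \cite{FC90}). At the cusp of $A^*_{nd}$, the form $d\log t_1\wedge\dots\wedge d\log t_{nd}$ on the split torus trivializes the even powers of $\mathcal L$ over $\Z$. For a suitable even $m$, choose $\sigma\in H^0(Y^*,\mathcal L^m)$ which has the value $1$ at every cusp. Let $C^*$ be its divisor and $C=C^*\cap Y$.

\begin{defn}
We denote by $W$ the image in $\mathcal A$ of the restriction of $\frac1m\nu$ to $C\times Y$. It is a cycle of dimension $r+\mu-1$.
\end{defn}

\subsection{Linear periods}

By (A2), $\tau$ is self-dual, has trivial central character, and has a Shalika model. For $\varphi\in\tau$ and $z\in\C$, put
\[
\mathcal P(\varphi,z)=\int_{\R_{>0}M_H(F)\backslash M_H(\A)}\varphi\left(\begin{smallmatrix}m_1&\\&m_2\end{smallmatrix}\right)\left|\frac{\det m_1}{\det m_2}\right|^zdm_1\,dm_2 .
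\]

\begin{thmI}[Friedberg-Jacquet \cite{FJ93}]
The integral converges for all $z$. If $\varphi$ is spherical at all finite places, with archimedean component $\varphi_\infty$, then
\[
\mathcal P(\varphi,z)=\mathcal P_\infty(\varphi_\infty,z)\,L(\tfrac12+z,\tau).
\]
Here $\mathcal P_\infty$ is holomorphic at $z=0$, and $\mathcal P_\infty(\,\cdot\,,0)$ is a product of non-zero $M_H(F_v)$-invariant linear forms $\mathcal P_v$ on the $\tau_v$.
\end{thmI}

We fix the forms $\mathcal P_v$ in advance. This normalizes the map $\varphi\mapsto\varphi_\infty$; for $n=1$ it amounts to fixing the first Fourier coefficient. By our assumption, $\mathcal P(\varphi,0)=0$ for all such $\varphi$.

\begin{thmII}[Sun \cite{Sun19}; see also {\cite[\S6.6]{GR14}}]
Put $q=n^2+n-1$. The product of $\mathcal P_v$ with a non-zero $M_H$-invariant linear form on $E_v\otimes\det^{n+1}$ induces a non-zero map
\begin{multline*}
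H^q(\mathfrak{gl}_{2n},\R_{>0}\mathrm{SO}(2n);\tau_v\otimes E_v\otimes{\det}^{n+1})\\
\longrightarrow H^q(\mathfrak{gl}_n\times\mathfrak{gl}_n,\R_{>0}\mathrm{SO}(n)^2;\C)=\C.
\end{multline*}
\end{thmII}

We shall also use two vanishing results.

\begin{thmIII}[Ash-Ginzburg-Rallis \cite{AGR93}, Jacquet-Rallis \cite{JR92}]
Every cusp form on $G(\A)$ has integral zero over $H(F)\backslash H(\A)$. Every cusp form on $\GL_{2n}(\A)$ has integral zero over $\Sp_{2n}(F)\backslash\Sp_{2n}(\A)$.
\end{thmIII}

\subsection{Eisenstein series}

Let $I(s)$ be the space of $K_f$-invariant, $K_\infty$-finite vectors in the normalized induction of $\tau|\det|^s$ from $P(\A)$ to $G(\A)$. For $f\in I(s)$, the Eisenstein series $\Eis(f)$ has constant term $\Eis(f)_P=f+\mathrm M(s)f$, where $\mathrm M(s)f\in I(-s)$. Its constant terms along all other proper standard parabolic subgroups vanish. The algebra $\T$ acts on $I(\pm\frac12)$ through $\T/\m$.

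\begin{lem}\label{hol}
The series $\Eis(f)$ is holomorphic at $s=\frac12$. Every square-integrable $K_f$-invariant automorphic form on $G(\A)$ killed by $\m^{(N)}$ is cuspidal.
\end{lem}

\begin{proof}
The operator $\mathrm M(s)$ is the product of
\[
\frac{L(s,\tau)\,L(2s,\tau,\wedge^2)}{L(s+1,\tau)\,L(2s+1,\tau,\wedge^2)}
\]
and an archimedean operator. The latter is holomorphic for $\mathrm{Re}(s)>0$, since $\tau_\infty$ is tempered. At $s=\frac12$ the denominator is non-zero, and the simple pole of $L(2s,\tau,\wedge^2)$ is cancelled by the zero of $L(s,\tau)$. This proves the first assertion.

Let $\sigma_1\otimes\dots\otimes\sigma_k\otimes\pi_0$ be the cuspidal support of an automorphic representation with eigenvalues $\m^{(N)}$, where $\pi_0$ lives on a symplectic group. By \cite{Art13} or \cite{CFK24}, $\pi_0$ has a weak transfer $\Pi_0$ to a general linear group. By Jacquet-Shalika \cite{JS81}, the isobaric sum of $\Pi_0$ and all the $\sigma_i$, $\sigma_i^\vee$ is
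\begin{equation}\label{isob}
\tau|\det|^{1/2}\boxplus1\boxplus\tau|\det|^{-1/2}.
\end{equation}
Hence either $k=0$, or the support is $(M,\tau|\det|^{\pm1/2})$. A square-integrable form of the second kind would be a residue of $\Eis$ at $s=\frac12$.
\end{proof}

On a Siegel set, let $y_{\min}$ and $y_{\max}$ be the smallest and largest eigenvalues of the imaginary part of the variable in the Siegel upper-half space. We call a function \emph{admissible} if it and each of its invariant derivatives satisfy, for every $a>0$, an estimate
\begin{equation}\label{adm}
O\bigl(y_{\min}^{\,a'}\,y_{\max}^{-a}\bigr)\quad\text{for some }a'.
\end{equation}
The difference $\Eis(f)-\Eis(f)_P$ is rapidly decreasing on Siegel sets (cf. \cite[I.2.12]{MW95}). Since cusp forms on $\GL_{2n}$ are rapidly decreasing in $y_{\max}/y_{\min}$, both $\Eis(f)_P$ and $\Eis(f)$ are admissible. A Siegel set of $H$ is covered by finitely many Siegel sets of $G$ for Borel subgroups contained in $P$. Hence the same estimates hold on $H$. They are locally uniform in $s$.

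Put $Y_P=P_H(F)\backslash H(\A)/K_H$. Choose a small neighbourhood of the pairs of cusps in $Y^*\times Y^*$, disjoint from $C^*\times Y^*$. Its intersection $\Omega$ with $Y\times Y$ is naturally an open subset of $Y_P$. Let $\rho$ be a smooth function with bounded invariant derivatives, supported in $\Omega$ and equal to $1$ on a smaller such neighbourhood. The above estimates give the following:
\begin{equation}\label{rapid}
\begin{minipage}{0.82\textwidth}
$\Eis(f)-\Eis(f)_P$ is rapidly decreasing on $\Omega$. Outside the smaller neighbourhood, $\Eis(f)$ is rapidly decreasing on $Y\times Y$, and $\Eis(f)_P$ is rapidly decreasing on $\{y\ge1\}\subset Y_P$.
\end{minipage}
\end{equation}
Fix a smooth function $\kappa$ which is $0$ on $(0,1]$ and $1$ on $[2,\infty)$. For $T\ge1$, put $\kappa_T=\kappa(y/T)$.

\begin{lem}\label{period}
For each $f\in I(\frac12)$, we have
\[
\int_{H(F)\backslash H(\A)}\Bigl\{\Eis(f)(h)-\sum_{\gamma\in P_H(F)\backslash H(F)}\bigl(\kappa_T\,\Eis(f)_P\bigr)(\gamma h)\Bigr\}\,dh=0 .
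\]
\end{lem}

\begin{proof}
We follow the method of \cite{GRS99}. Extend $f$ to a flat section $f_s$. By \eqref{rapid}, the integral converges and is holomorphic in $s$ away from the poles of $\Eis(f_s)$. Hence it suffices to show that it vanishes for large $\mathrm{Re}(s)$.

The $H(F)$-orbits on the Lagrangians $\Lambda'\subset B$ are indexed by $0\le i\le n$, where $\dim(\Lambda'\cap B_1)=n-i$. Together with the subtracted sum, the orbit $i=0$ contributes
\[
\int_{P_H(F)\backslash H(\A)}\bigl\{(1-\kappa_T)f_s-\kappa_T\,\mathrm M(s)f_s\bigr\}\,dh.
\]
By the Iwasawa decomposition, each of the two terms is a convergent integral in $y$ times a period $\mathcal P(\varphi,0)$. So it is zero.

For $i\ge1$, the stabilizer is $(\GL_{n-i}\times\GL_{n-i}\times\Sp_{2i})\ltimes(N_1\times N_2)$. Here $N_j$ is the unipotent radical of the stabilizer of $\Lambda'\cap B_j$ in $\Sp(B_j)$, and $\Sp_{2i}$ is embedded diagonally. Apart from integrals over sets of finite volume, the unfolded integral runs over $\Sp_{2i}(\A)$ and, if $i<n$, over the norms $|\det g_1|,|\det g_2|$ of the two linear blocks. The cusp form is bounded, and it decreases rapidly when $|\det g_j|^{1/(n-i)}$ is large compared with $y^{1/2n}$. In the remaining region the factor $y^{\mathrm{Re}(s)}$ gives absolute convergence, as it does for the doubling integral on $\Sp_{2i}(\A)$.

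If $i<n$, then $N_1\times N_2$ maps onto the unipotent radical of the stabilizer of $(\Lambda'\cap B_1)\oplus(\Lambda'\cap B_2)$ in $\GL(\Lambda')$. So the integral vanishes by cuspidality. If $i=n$, the inner integral is a symplectic period of a vector in $\tau$, and it vanishes by Theorem III.
\end{proof}

\section{Boundary cycles and their heights}

\subsection{The motive of the cusps}

We use motives with rational or complex coefficients and their six operations \cite{CD19}. These commute with the $l$-adic realization \cite{CD16} and with the Hodge realization \cite{Tub25}. Let $\mathcal K$ be the direct summand of $\pi_*\one(\mu)[2\mu]$ with realization $\V$ (cf. \cite{DM91}). Let $j:X\to X^*$ be the inclusion, and $i:S\to X^*$ that of the finite set of cusps. Put
\[
\M_c=R\Gamma(X^*,j_!\mathcal K)(r)[2r-1],\qquad \M=R\Gamma(X^*\setminus S,j_!\mathcal K)(r)[2r-1],
\]
and $\M_\partial=R\Gamma(S,i^!j_!\mathcal K)(r)[2r]$. We have an exact triangle of motives over $\Q$
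\begin{equation}\label{tri}
\M_c\longrightarrow\M\xrightarrow{\ \res\ }\M_\partial\xrightarrow{\ \delta\ }\M_c[1].
\end{equation}
Hecke correspondences extend to finite correspondences of $X^*$ preserving $S$, and so $\T$ acts on \eqref{tri}.

The variety $C^*\times Y^*$ is proper of dimension $r-1$, and $\iota$ maps it into $X^*\setminus S$. Restriction to it, followed by $\frac1m\nu$ and the trace, gives a morphism
\[
w:\M\longrightarrow\one(1)[1].
\]
The group $\Hom(\M_c,\one(1)[1])$ is a direct summand of $\CH_{r+\mu-1}(\mathcal A)\otimes\C$ as a $\T$-module, and the restriction of $w$ to $\M_c$ is the class of $W$.

\begin{thmIV}[Pink \cite{Pin92}, Burgos-Wildeshaus \cite{BW04}]
Put $X_M=M(F)\backslash M(\A)/\R_{>0}(K\cap M(\A))$. There is a Hecke equivariant isomorphism
\[
H^k(S,i^*j_*\V)\simeq\bigoplus_{k'+k''=k}H^{k'}(X_M,H^{k''}(\fu,\V)).
\]
The Galois action and the Hodge structure on the part given by a Kostant component are those of a Tate object, determined by the central character. In particular, the part given by $E^-$ is a sum of copies of $\one(-b)$.
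\end{thmIV}

\begin{lem}\label{bdry}
For every $N$, the $\m^{(N)}$-parts of $H^0(\M_\partial)$ and $H^{-1}(\M_\partial)$ are sums of copies of $\one$, in the $l$-adic and Hodge realizations. Moreover, the $\m$-part is a direct summand $\M_{\partial,\m}$ of the motive $\M_\partial$, and the Betti realization gives an isomorphism
\[
\Hom(\one,\M_{\partial,\m})\xrightarrow{\ \sim\ }H^0(\M_\partial)_\m .
\]
\end{lem}

\begin{proof}
By Verdier duality, $H^{-k}(\M_\partial)$ is dual to $H^{2b+k}(S,i^*j_*\V)(b)$. By Franke \cite{Fra98}, every system of eigenvalues in the cohomology of $X_M$ comes from an isobaric representation. If it induces $\m^{(N)}$, its normalization $\sigma'$ is such that $\sigma'\boxplus1\boxplus\sigma'^\vee$ equals \eqref{isob}. Hence $\sigma'=\tau|\det|^{\pm1/2}$.

Thus only cuspidal cohomology of $X_M$ contributes, and it lies in degrees $k'\ge dn^2=b$ (cf. \cite[Lemme 3.14]{Clo90}). The infinitesimal character shows that the Kostant component is $E$ or $E^-$. The former occurs only in total degrees at least $b+r$, and
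\[
b+r=2b+dn>2b+1.
\]
So only $E^-$ occurs in degrees $2b$ and $2b+1$. The first assertion now follows from Theorem IV.

In a smooth toroidal compactification of $\mathcal A$, the strata over $S$ are split tori over cyclotomic fields (cf. \cite{Pin90}). Hence $\M_\partial$ lies in the triangulated category of Artin-Tate motives over $\Q$. This category has a $t$-structure, on whose heart the realizations are exact and faithful, and it has no $\mathrm{Ext}^k$ for $k\ge2$ (cf. \cite{DG05}). Therefore $\M_\partial$ is the sum of its shifted cohomology objects. The image of $\T$ in its endomorphism ring is finite-dimensional modulo a nilpotent ideal, which gives the summand $\M_{\partial,\m}$. Its cohomology objects in degrees $0$ and $-1$ are sums of copies of $\one$, and the last assertion follows from $\mathrm{Ext}^1(\one,\one)=0$.
\end{proof}

\begin{prop}\label{homtriv}
For every $N$, the $\m^{(N)}$-component of the cohomology class of $W$ is zero, and the map $H^{-1}(\M)\to\C(1)$ induced by $w$ vanishes on the $\m^{(N)}$-part.
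\end{prop}

\begin{proof}
The class $[W]$ lies in $H^{2b+2}(X,V)$. Being a cycle class, it has the lowest possible weight, and so it comes from the intersection cohomology of $X^*$. By \cite{Loo88,SS90}, its $\m^{(N)}$-component is represented by a square-integrable harmonic form killed by $\m^{(N)}$. By Lemma \ref{hol}, this form is cuspidal.

Let $\xi$ be a cuspidal harmonic form of the complementary degree $2r-2$. It is rapidly decreasing, and hence defines a class with compact support (cf. \cite{Bor81}). Its pairing with $[W]$ is $\int_{Y\times Y}\nu(\iota^*\xi)\wedge\theta$, where $\theta$ is the invariant Chern form of $\mathcal L$ on the first factor. This is a period of a cusp form over $H$, and it vanishes by Theorem III. The pairing between cuspidal harmonic forms of complementary degrees is perfect and Hecke equivariant. This proves the first assertion.

It follows that on the $\m^{(N)}$-part, $w$ kills the image of $H^{-1}(\M_c)$. So it factors through a subobject of $H^{-1}(\M_\partial)$. By Lemma \ref{bdry} this subobject has weight $0$, whereas $\C(1)$ has weight $-2$.
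\end{proof}

\subsection{The Eisenstein class}

For a motive $\mathcal N$, we denote by $H^\bullet_{\mathscr D}(\mathcal N)$ its complexified real Deligne cohomology. It is computed from the Hodge realization by the complex $\mathrm{Cone}(F^0\oplus\overline F{}^0\to\mathcal N_\C)[-1]$. Thus we have an exact sequence
\begin{equation}\label{del}
0\to H^{-1}(\mathcal N)/(F^0+\overline F{}^0)\to H^0_{\mathscr D}(\mathcal N)\to(F^0\cap\overline F{}^0)H^0(\mathcal N)\to0 .
\end{equation}
We identify $H^0_{\mathscr D}(\one(1)[1])$ with $\C$ in such a way that $u\in\Q^\times$ has the class $\log|u|$.

Let $\mathscr C^\bullet$ be the complex of $\V\otimes\C$-valued forms on $X(\C)$ with admissible coefficients. It is bigraded by total Hodge type, and it computes $R\Gamma(X^*\setminus S,j_!\V)$ together with both filtrations. Indeed, take a smooth toroidal compactification with boundary $\Delta=\Delta_0\cup\Delta_1$, where $\Delta_0$ consists of the components lying over $S$. After a barycentric subdivision, $\Delta_0$ is the whole preimage of $S$. Then \eqref{adm} means logarithmic growth along $\Delta_0$ and rapid decrease along $\Delta_1$. The Dolbeault lemma of Harris-Phong \cite{HP86}, applied one variable at a time, changes the exponents of the logarithms by a bounded amount. It shows that $\mathscr C^\bullet$ is a filtered resolution of the logarithmic de Rham complex of the canonical extension twisted by $-\Delta_1$ (cf. \cite{HZ94}). This description is compatible with Hecke operators and with pullbacks.

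Hence a class in $H^0_{\mathscr D}(\M)$ is given by a triple $(\omega,\omega',\eta)$ in $\mathscr C^\bullet$, where $\omega\in F^r$ and $\omega'\in\overline F{}^r$ are closed of degree $2r-1$, and $\omega-\omega'=d\eta$. For a $V$-valued form $\xi$, put $\xi^H=\nu(\iota^*\xi)$. Then we have
\begin{equation}\label{wint}
w(\omega,\omega',\eta)\doteq\frac1m\int_{C\times Y}\eta^H.
\end{equation}
Here and below, $\doteq$ denotes equality up to a non-zero factor depending only on $F$, $n$ and $V$.

We now construct such a triple. Let $\mathscr I^\bullet(s)$ be the $(\mathfrak g,K_\infty)$-complex of $I(s)\otimes V$. It is a bigraded complex of $V$-valued forms on $P(F)\backslash G(\A)/K$.

The map $E_v\to\wedge^{n(n+1)}\fu_{H,v}^*$ of Lemma \ref{alg} gives a non-zero invariant linear form on $E_v\otimes\det^{n+1}$. By Theorem II, we may choose a cocycle $\beta_v$ of degree $n^2+n-1$, with values in $\tau_v|\det|^{n+1}\otimes E_v$, whose restriction to $M_H(F_v)$ has non-zero image in $\C$. On each factor of $\mathrm O(n)\times\mathrm O(n)$, the character of $\wedge^{n(n+1)}\fu_{H,v}^*$ and the orientation character of the symmetric space are both $\det^{n+1}$. Hence this image is unchanged by $\mathrm O(n)\times\mathrm O(n)$, and by averaging we may assume that $\beta_v$ is $\mathrm O(2n)$-invariant.

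Let $\beta$ be the exterior product of the $\beta_v$ and an invariant volume form on $F_\infty^{\times\circ}/\R_{>0}$. We view it as a closed cuspidal $E$-valued form on $X_M$. Its degree is $d(n^2+n-1)+d-1=r-1$.

Write a point of the Siegel upper-half space as $\mathbf x+\sqrt{-1}\,\mathbf y$. We regard the elements of $E\subset\wedge^r\fu^*\otimes V$ as constant $V$-valued holomorphic $r$-forms in a variable $\mathbf u\in\fu$. Then $\exp(\mathbf u)\beta$ is a $V$-valued form of degree $2r-1$ in $(\mathbf u,\mathbf y)$. It is closed, since $\beta$ is closed and $E$ consists of cocycles. For $t\in\R$, let $\omega_t$ be its pullback under the $P(F_\infty)$-equivariant map
\[
\mathbf x+\sqrt{-1}\,\mathbf y\longmapsto(\mathbf x+\sqrt{-1}\,t\mathbf y,\ \mathbf y).
\]
The modulus character of $P$ is $|\det|^{2n+1}$, so the $\omega_t$ belong to $\mathscr I^{2r-1}(\frac12)$. By the homotopy formula, they are all cohomologous within $\mathscr I^\bullet(\frac12)$.

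The Hodge filtration on $V$ at $\mathbf x+\sqrt{-1}\,\mathbf y$ is the translate by $\exp(\mathbf x+\sqrt{-1}\,\mathbf y)$ of the filtration split by the centre of $M$. Since $E_v\subset\wedge^\bullet\fu_v^*\otimes V_v^0$, we have $\omega_1\in F^r$. In the same way, $\omega_{-1}\in\overline F{}^r$. Write
\[
\omega_1-\omega_{-1}=d(\alpha^++\alpha+\alpha^-)
\]
in $\mathscr I^\bullet(\frac12)$, with $\alpha^+\in F^r$, $\alpha^-\in\overline F{}^r$ and $\alpha$ of type $(r-1,r-1)$. Put $\omega=\omega_1-d\alpha^+$ and $\omega'=\omega_{-1}+d\alpha^-$, so that $\omega-\omega'=d\alpha$.

By Lemma \ref{hol}, $\Eis$ is a morphism of bigraded complexes $\mathscr I^\bullet(\frac12)\to\mathscr C^\bullet$. Therefore we obtain a class
\[
\hat e=(\Eis(\omega),\Eis(\omega'),\Eis(\alpha))\in H^0_{\mathscr D}(\M)
\]
killed by $\m$. Let $e\in H^0(\M)$ be its Betti class.

\begin{defn}\label{defZ}
Let $\mathbf z\in\Hom(\one,\M_{\partial,\m})$ be the unique element whose Betti class is $\res(e)$ (cf. Lemma \ref{bdry}). The \emph{boundary cycle} of $\tau$ is $Z=\delta\mathbf z$. It is a class in the motivic cohomology with compact support $H_c^{2(r+\mu)}(\mathcal A,\C(r+\mu))$. Both $\mathbf z$ and $Z$ are killed by $\m$.
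\end{defn}

\subsection{Heights}

We describe Beilinson's height \cite{Bei87} in terms of extensions, as in Scholl \cite{Sch94}. A \emph{lift of $\mathbf z$ at $\infty$} is a class $x\in H^0_{\mathscr D}(\M)_\m$ whose residue is the Deligne class of $\mathbf z$. We put $h_\infty=w(x)\in\C$.

For a prime $p$, take a prime $l\ne p$ and a sufficiently large finite extension $L/\Q_p$, with maximal unramified extension $L^{\rm ur}$. A \emph{lift of $\mathbf z$ at $p$} is a class $x$ in the $l$-adic Galois hypercohomology $H^0(L^{\rm ur},\M)_\m$ whose residue is the class of $\mathbf z$. We put
\[
h_p=w(x)\in H^1(L^{\rm ur},\Ql(1))\simeq\Ql\simeq\C,
\]
where the first isomorphism is the valuation, normalized so that $p$ has valuation $1$.

We shall see that lifts exist at every place, and that these numbers do not depend on them. The height is
\[
\langle Z,W\rangle=h_\infty-\sum_ph_p\log p .
\]

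\section{Main results}

We first treat the finite places.

\begin{thm}\label{fin}
For every prime $p$, there is a lift of $\mathbf z$ at $p$, and $w$ vanishes on $H^0(L^{\rm ur},\M)_\m$. In particular, $h_p=0$.
\end{thm}

\begin{proof}
Choose an auxiliary level $N_0\ge3$ prime to $p$, and put $N=pN_0$. Let $L$ contain the $N_0$-th roots of unity and all conjugates of $F$, and let $R$ be the ring of integers of $L^{\rm ur}$.

Let $\mathcal X$ be the Pappas-Rapoport splitting model of $X$ over $\mathcal O_L$ (cf. \cite{PR05}). If $p$ is unramified in $F$, it is the usual integral model. It carries the universal abelian scheme. It is smooth, since for a principal polarization its local model is an iterated bundle of Lagrangian Grassmannians. By Lan \cite{Lan18}, it has smooth toroidal compactifications $\overline{\mathcal X}$ whose boundary has relative normal crossings, and the Hecke correspondences away from $N$ extend to them after refinement.

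Let $\mathcal X'\subset\overline{\mathcal X}$ be the open set where the semi-abelian scheme is not a torus. We again write $j$ for the inclusion of $\mathcal X$. The sheaf $\V$ is lisse on $\mathcal X$ and tame along the boundary. Hence, by local acyclicity, the restriction map
\[
H^{2r-1}(\mathcal X'_R,j_!\V(r))\longrightarrow H^0(\M)
\]
to the geometric generic fibre is an isomorphism. Its inverse gives a section
\[
\mathrm{sp}:H^0(\M)\longrightarrow H^0(L^{\rm ur},\M),
\]
which commutes with $\T^{(N)}$ and with Frobenius. The same construction applies to $\M_c$ and $\M_\partial$, compatibly with \eqref{tri}.

Let $x$ be the $\m$-component of $\mathrm{sp}(e)$. Since $\res(e)$ is Galois invariant, $\res(x)$ is invariant under Frobenius. It differs from the class of $\mathbf z$ by a Frobenius invariant element of $H^{-1}(\M_\partial)_\m(-1)$. There is no such element other than $0$, by Lemma \ref{bdry}. Hence $x$ is a lift of $\mathbf z$.

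Next we show that $w\circ\mathrm{sp}=0$. Map $Y\times Y$ to $\overline{\mathcal X}\times A^*_{nd}$ over $R$, by $\iota$ and by the first projection. Let $\mathcal S$ be the normalization of the closure of the image in the function field of $Y\times Y$. It is proper and flat over $R$, of relative dimension $r$. Let $\mathcal S_0\subset\mathcal S$ be the complement of the preimage of $\mathcal X'$.

If a product of two abelian varieties degenerates to a torus, so does each factor. Hence $\mathcal S_0$ maps to the cusp of $A^*_{nd}$, where $\mathcal L^m$ is trivialized over $\Z$. This gives a relative Chern class
\[
c\in H^2(\mathcal S,\mathcal S_0;\Ql(1)).
\]
On the generic fibre, $c$ is the class of the divisor of $\sigma$, because $\sigma$ agrees with this trivialization at the cusps.

As $\mathcal S$ is normal, the morphism of sheaves $\nu$ extends over the preimage of $\mathcal X$. So every $\tilde x\in H^{2r-1}(\mathcal X'_R,j_!\V(r))$ gives a class $\nu(\iota^*\tilde x)\in H^{2r-1}(\mathcal S\setminus\mathcal S_0,\Ql(r))$, and hence a class
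\[
\nu(\iota^*\tilde x)\cup c\in H^{2r+1}(\mathcal S,\Ql(r+1)).
\]
This group is zero by proper base change, because the special fibre has dimension $r$ over a separably closed field. The trace of this class on the generic fibre is a non-zero multiple of $w(\tilde x)$. Therefore $w\circ\mathrm{sp}=0$.

Finally, let $x\in H^0(L^{\rm ur},\M)_\m$ be arbitrary, with geometric class $\bar x$. Then $x-\mathrm{sp}(\bar x)$ lies in the $\m^{(N)}$-part of $H^1(L^{\rm ur},H^{-1}(\M))$. By Proposition \ref{homtriv}, it is killed by $w$. Hence $w(x)=0$.
\end{proof}

The whole height is therefore archimedean, and it is computed as follows:

\begin{thm}\label{arch}
The class $\hat e$ is a lift of $\mathbf z$ at $\infty$. For every such lift $x$, we have
\[
w(x)=c_\infty\cdot L'(\tfrac12,\tau),
\]
where $c_\infty\ne0$ depends only on $F$, $V$ and the choices of $\beta_v$ and $\mathcal P_v$.
\end{thm}

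\begin{proof}
By Lemma \ref{bdry} and \eqref{del}, a class in $H^0_{\mathscr D}(\M_\partial)_\m$ is determined by its Betti class. Hence $\hat e$ is a lift. The difference of two lifts has its Betti class in $F^0\cap\overline F{}^0$ and in the image of $H^0(\M_c)$, which has weights at most $-1$. So this Betti class is zero. By \eqref{del} and Proposition \ref{homtriv}, $w$ takes the same value on all lifts.

Put $\eta=\Eis(\alpha)^H$. By \eqref{wint}, it remains to compute
\[
J=\frac1m\int_{C\times Y}\eta .
\]
Comparing types in $\omega-\omega'=d\alpha$, we find
\begin{equation}\label{types}
\partial\eta=\Eis(\omega)^H,\qquad\bar\partial\eta=-\Eis(\omega')^H,\qquad\partial\bar\partial\eta=0.
\end{equation}
The same identities hold for the constant terms, which are forms on $Y_P$. We denote these constant terms by $\eta_P$, $\omega_P$ and $\omega'_P$.

\vspace*{1mm}
\noindent(I) \emph{Stokes' formula.} Let $g=\frac1m\log\|\sigma\|$ for the Hodge metric, viewed as a function of the first variable. With $dd^c$ suitably normalized, the Poincar\'e-Lelong formula reads
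\[
\tfrac1m\delta_{C\times Y}=\theta+dd^cg .
\]
Near a cusp, the norm of $d\log t_1\wedge\dots\wedge d\log t_{nd}$ is a universal constant divided by the covolume of the lattice of vanishing cycles. So it is a constant multiple of $y_1$, with the same constant at all cusps. Since $\sigma$ has the value $1$ at the cusps, we may scale the metric so that
\begin{equation}\label{gasym}
g=\log y_1+O(e^{-\varepsilon y_{\min}})\quad\text{on }\Omega.
\end{equation}

Put $\chi_T=1-\rho\kappa_T$. This function equals $1$ on $C\times Y$, and $\chi_T\eta$ is rapidly decreasing together with its derivatives. Hence
\[
J=\int_{Y\times Y}\chi_T\,\eta\wedge\theta+\int_{Y\times Y}g\,dd^c(\chi_T\eta).
\]
The top form $\eta\wedge\theta$ is given by the restriction to $H(\A)$ of an Eisenstein series $\Eis(f)$ with $f\in I(\frac12)$. By \eqref{rapid}, the first integral differs from the integral in Lemma \ref{period} by $o(1)$ as $T\to\infty$. So it tends to zero.

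In the second integral, we have $dd^c(\chi_T\eta)=-dd^c(\rho\kappa_T\eta)$ by \eqref{types}, and this is supported in $y\ge T$. By \eqref{rapid} and \eqref{gasym}, we may replace $\eta$ by $\eta_P$, $g$ by $\log y_1$, and $\rho$ by $1$, each with an error $o(1)$. Therefore
\begin{equation}\label{J1}
J\doteq\lim_{T\to\infty}\int_{Y_P}\log y_1\cdot\partial\bar\partial(\kappa_T\eta_P).
\end{equation}

\vspace*{1mm}
\noindent(II) \emph{Removal of the central values.} Let $\xi\in\mathscr I^\bullet(\pm\frac12)$, let $\zeta$ be a $P_H(F_\infty)$-invariant form of complementary degree, and let $\phi\in C_c^\infty(\R_{>0})$. Then
\begin{equation}\label{van}
\int_{Y_P}\phi(y)\,\zeta\wedge\xi^H=0,
\end{equation}
since by the Iwasawa decomposition the integral is a multiple of a period $\mathcal P(\varphi,0)$. Note that the forms $\partial\log y_j$ and $\bar\partial\log y_j$ are invariant. The integrands below have compact support in $y$ and decrease rapidly in the other directions, so we may integrate by parts. We have
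\[
\partial\bar\partial(\kappa_T\eta_P)=\partial(\bar\partial\kappa_T\wedge\eta_P)-d\kappa_T\wedge\omega_P'.
\]
The first term contributes $-\int\partial\log y_1\wedge\bar\partial\kappa_T\wedge\eta_P$ to \eqref{J1}, which is zero by \eqref{van}.

In the second term, \eqref{van} allows us to replace $\log y_1$ by $\frac12\log(y_1/y_2)$, since the difference is $\frac12\log y$. We have $\omega'_P=(\omega'+\mathrm M(\frac12)\omega')^H$. The modulus character of $P_H$ is $y^{n+1}$. Hence for $\xi\in\mathscr I^{2r-1}(s)$, the integral
\[
\int_{Y_P}\log(y_1/y_2)\,d\kappa_T\wedge\xi^H
\]
is a constant times $T^{s-1/2}$. So $\mathrm M(\frac12)\omega'$ contributes $O(T^{-1})$, while the contribution of $\omega'$ is independent of $T$. For $s=\frac12$, this integral vanishes when $\xi$ is exact in $\mathscr I^\bullet(\frac12)$, by another integration by parts and \eqref{van}. As $\omega'$ is cohomologous to $\omega_0$, we obtain
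\begin{equation}\label{J2}
J\doteq\frac{d}{dz}\bigg|_{z=0}\int_{Y_P}(y_1/y_2)^z\,d\kappa_1\wedge\omega_0^H .
\end{equation}

\vspace*{1mm}
\noindent(III) \emph{The modular symbol.} Since $\nu$ is $H$-invariant, the factor $\exp(\mathbf x)$ disappears from $\omega_0^H$. Thus $\omega_0^H$ is the image of $\beta$ under restriction to $M_H$ and the map $E\to\wedge^r\fu_H^*$ of Lemma \ref{alg}. In an invariant frame its coefficient is $\varphi_\beta|\det|^{n+1}$ for some $\varphi_\beta\in\tau$. By the choice of the $\beta_v$, we have $\mathcal P_\infty(\varphi_{\beta,\infty},0)\ne0$.

We integrate first over $U_H(F)\backslash U_H(\A)$, and then along the central rays, on which $d\kappa_1$ has total mass $1$. This turns the integral in \eqref{J2} into a non-zero constant times $\mathcal P(\varphi_\beta,z)$. By Theorem I and $L(\frac12,\tau)=0$, we conclude that
\[
J\doteq\mathcal P_\infty(\varphi_{\beta,\infty},0)\cdot L'(\tfrac12,\tau).\qedhere
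\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The assertion (i) is contained in Proposition \ref{homtriv}, and (ii) follows from Theorems \ref{fin} and \ref{arch}.

For (iii), suppose that $Z=0$, or that $tW=0$ for some $t\notin\m$. We claim that there is an element
\[
u\in\Hom(\one,\one(1)[1])=\Q^\times\otimes\C
\]
whose class at each place is $w(x)$ for some lift $x$ of $\mathbf z$ at that place.

If $Z=0$, then by \eqref{tri} we have $\mathbf z=\res(\mathbf e)$ for some $\mathbf e\in\Hom(\one,\M)$. Choose $t\equiv1\pmod\m$ which kills the components of $H^\bullet(\M)$ at all other maximal ideals. Then $t^2\mathbf e$ gives a lift of $\mathbf z$ at every place, and we take $u=w(t^2\mathbf e)$.

If $tW=0$, we may assume that $t\equiv1\pmod\m$. Then $w\circ t$ vanishes on $\M_c$. By \eqref{tri}, we have $w\circ t=w'\circ\res$ for some $w':\M_\partial\to\one(1)[1]$, and we take $u=w'(\mathbf z)$. If $x$ is a lift of $\mathbf z$ at some place, so is $tx$, and $w(tx)=w'(\res\,x)$ is the class of $u$. This proves the claim.

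By Theorem \ref{fin}, $u$ has valuation zero at every prime. Hence $u=0$. By Theorem \ref{arch}, this forces $L'(\frac12,\tau)=0$, which proves the first assertion of (iii). Finally, by (i) there is $t_0\notin\m$ such that $t_0W$ is homologically trivial. By what we have just shown, $t_0W$ is non-zero after localization at $\m$.
\end{proof}

\section{Appendix}

\subsection{Existence of simple zeros}

Corollary \ref{cor} follows from Fact 1.1, Theorem \ref{main} and the next proposition.

\begin{prop}
Let $(k_v)_v$ be integers with $\sum k_v$ odd and $\max k_v\le2\min k_v$. If $\min k_v$ is sufficiently large, there is an everywhere unramified cuspidal representation $\tau$ of $\mathrm{PGL}_2(\A)$ of weights $(2k_v)_v$ such that $L(s,\tau)$ has a simple zero at $s=\frac12$.
\end{prop}

\begin{proof}
All everywhere unramified representations of these weights have root number $-1$. Identify $a\in\A^\times$ with $\mathrm{diag}(a,1)$. By Hecke's integral representation, it suffices to find a cusp form $\varphi$ of level one and of these weights with
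\[
\int_{F^\times\backslash\A^\times}\varphi(a)\log|a|\,d^\times a\ne0.
\]

Let $\Phi_v$ be the matrix coefficient of the unit vector of weight $2k_v$ in the discrete series. It is supported on $\mathrm{PGL}_2(\R)^+$, where $|\Phi_v(g)|=\cosh(\varrho/2)^{-2k_v}$ and $\varrho$ is the hyperbolic distance by which $g$ moves $\sqrt{-1}$. Let $\Phi$ be the product of the $\Phi_v$ and the characteristic function of $\mathrm{PGL}_2(\widehat{\mathcal O})$. For totally positive $a_0\in F_\infty^\times$, the series
\[
\varphi(g)=\sum_{\gamma\in\mathrm{PGL}_2(F)}\Phi(a_0^{-1}\gamma g)
\]
is a cusp form of the required type. Its integral is a sum over $\gamma\in\mathrm{PGL}_2(F)/F^\times$.

Put $c=\int_{\A^\times}\Phi(a)\,d^\times a$, so that $c\gg\prod k_v^{-1/2}$. The identity contributes $c\log|a_0|$. The Weyl element contributes $-(-1)^{\sum k_v}c\log|a_0|$, which is the same number.

Every other $\gamma$ carries the imaginary axis to a different geodesic. Choose $a_0$ with $|a_0|\ne1$ such that $a_0\sqrt{-1}$ lies on none of these countably many translates. For one fixed large weight, the sum of the integrals of $|\Phi|\cdot(1+|\log|a||)$ converges. Hence only finitely many of the contributing translates come within distance $1$ of $a_0\sqrt{-1}$, and so all of them stay at a distance bounded below. Comparing with the fixed weight, we see that their total contribution is $O(e^{-\varepsilon\min k_v})$. This is smaller than $2c\,|\log|a_0||$ when $\min k_v$ is large.
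\end{proof}

\subsection{Frobenius eigenvalues}

The $l$-adic Abel-Jacobi class of the $\m$-component of $W$ lies in $H^1(\Q,H^{2b+1}(X_{\overline\Q},V)_\m(b+1))$. The following proposition relates the pure part of this coefficient module to $\tau$. It is not used elsewhere in this article.

\begin{prop}
Let $p\ne l$ be a sufficiently large prime which splits completely in $F$, and $\alpha_{\mathfrak p,i}^{\pm1}$ $(\mathfrak p\mid p,\ 1\le i\le n)$ the Satake parameters of $\tau$. Every eigenvalue of the geometric Frobenius at $p$ on the part of weight $2b+1$ of $H^{2b+1}(X_{\overline\Q},V)_\m$ is, up to sign, one of the numbers $p^{b+1/2}\alpha_{\mathfrak p,i}^{\pm1}$.
\end{prop}

\begin{proof}
By the congruence relation (cf. \cite{Wed00} and the appendix of \cite{Nek18}), such an eigenvalue is $p^{D/2}$ times an eigenvalue of the Satake parameter in the tensor product of the spin representations. The ideal $\m$ determines the latter up to sign. So the eigenvalue has the form
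\[
\pm\,p^{D/2}\prod_{\mathfrak p\mid p}\prod_{i=1}^n\gamma_{\mathfrak p,i},\qquad\gamma_{\mathfrak p,i}\in\{p^{1/2},\,p^{-1/2},\,\alpha_{\mathfrak p,i},\,\alpha_{\mathfrak p,i}^{-1}\}.
\]
We have $|\alpha_{\mathfrak p,i}|=1$ by \cite{Clo13}, and $D=2b+dn$. Hence the absolute value is $p^{b+1/2}$ only if one of the $dn$ factors is a Satake parameter and all the others are $p^{-1/2}$.
\end{proof}

\begin{thebibliography}{CKP26}

\bibitem[Art13]{Art13} J. Arthur, \emph{The endoscopic classification of representations}, AMS Colloq. Publ. 61, 2013.

\bibitem[AGR93]{AGR93} A. Ash, D. Ginzburg and S. Rallis, Vanishing periods of cusp forms over modular symbols, Math. Ann. 296 (1993).

\bibitem[BC22]{BC22} J. Bajpai and M. Cavicchi, Bloch-Beilinson conjectures for Hecke characters and Eisenstein cohomology of Picard surfaces, arXiv:2203.16435.

\bibitem[Bei87]{Bei87} A. Beilinson, Height pairing between algebraic cycles, in Lecture Notes in Math. 1289, Springer, 1987.

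\bibitem[Bor81]{Bor81} A. Borel, Stable real cohomology of arithmetic groups II, in \emph{Manifolds and Lie groups}, Birkh\"auser, 1981.

\bibitem[BW04]{BW04} J. I. Burgos and J. Wildeshaus, Hodge modules on Shimura varieties and their higher direct images in the Baily-Borel compactification, Ann. Sci. \'ENS 37 (2004).

\bibitem[CFK24]{CFK24} Y. Cai, S. Friedberg and E. Kaplan, Doubling constructions: global functoriality for symplectic and general spin groups, Invent. Math. 238 (2024).

\bibitem[CKP26]{CKP26} S. Canning, B. Kong, R. Pandharipande, D. Petersen, A. Pixton and J. Schmitt, A new tautological relation on $\overline{\mathcal M}_{2,14}$ in cohomology, arXiv:2611.17536.

\bibitem[CD16]{CD16} D.-C. Cisinski and F. D\'eglise, \'Etale motives, Compos. Math. 152 (2016).

\bibitem[CD19]{CD19} D.-C. Cisinski and F. D\'eglise, \emph{Triangulated categories of mixed motives}, Springer, 2019.

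\bibitem[Clo90]{Clo90} L. Clozel, Motifs et formes automorphes, in \emph{Automorphic forms, Shimura varieties, and $L$-functions I}, Academic Press, 1990.

\bibitem[Clo13]{Clo13} L. Clozel, Purity reigns supreme, Int. Math. Res. Not. (2013).

\bibitem[DL03]{DL03} H. Darmon and A. Logan, Periods of Hilbert modular forms and rational points on elliptic curves, Int. Math. Res. Not. (2003).

\bibitem[DG05]{DG05} P. Deligne and A. Goncharov, Groupes fondamentaux motiviques de Tate mixte, Ann. Sci. \'ENS 38 (2005).

\bibitem[DM91]{DM91} C. Deninger and J. Murre, Motivic decomposition of abelian schemes and the Fourier transform, J. Reine Angew. Math. 422 (1991).

\bibitem[FC90]{FC90} G. Faltings and C.-L. Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.

\bibitem[Fra98]{Fra98} J. Franke, Harmonic analysis in weighted $L_2$-spaces, Ann. Sci. \'ENS 31 (1998).

\bibitem[FJ93]{FJ93} S. Friedberg and H. Jacquet, Linear periods, J. Reine Angew. Math. 443 (1993).

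\bibitem[GRS99]{GRS99} D. Ginzburg, S. Rallis and D. Soudry, On a correspondence between cuspidal representations of $\GL_{2n}$ and $\widetilde{\Sp}_{2n}$, J. Amer. Math. Soc. 12 (1999).

\bibitem[GR14]{GR14} H. Grobner and A. Raghuram, On the arithmetic of Shalika models and the critical values of $L$-functions for $\GL_{2n}$, Amer. J. Math. 136 (2014).

\bibitem[GZ86]{GZ86} B. Gross and D. Zagier, Heegner points and derivatives of $L$-series, Invent. Math. 84 (1986).

\bibitem[Har93]{Har93} G. Harder, \emph{Eisensteinkohomologie und die Konstruktion gemischter Motive}, Lecture Notes in Math. 1562, Springer, 1993.

\bibitem[HP86]{HP86} M. Harris and D. H. Phong, Cohomologie de Dolbeault \`a croissance logarithmique \`a l'infini, C. R. Acad. Sci. Paris 302 (1986).

\bibitem[HZ94]{HZ94} M. Harris and S. Zucker, Boundary cohomology of Shimura varieties I, Ann. Sci. \'ENS 27 (1994).

\bibitem[Ike01]{Ike01} T. Ikeda, On the lifting of elliptic cusp forms to Siegel cusp forms of degree $2n$, Ann. of Math. 154 (2001).

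\bibitem[JR92]{JR92} H. Jacquet and S. Rallis, Symplectic periods, J. Reine Angew. Math. 423 (1992).

\bibitem[JS81]{JS81} H. Jacquet and J. Shalika, On Euler products and the classification of automorphic forms II, Amer. J. Math. 103 (1981).

\bibitem[Kaw10]{Kaw10} H. Kawamura, On certain constructions of $p$-adic families of Siegel modular forms of even genus, arXiv preprint, 2010.

\bibitem[Lan18]{Lan18} K.-W. Lan, Compactifications of splitting models of PEL-type Shimura varieties, Trans. Amer. Math. Soc. 370 (2018).

\bibitem[LL21]{LL21} C. Li and Y. Liu, Chow groups and $L$-derivatives of automorphic motives for unitary groups, Ann. of Math. 194 (2021).

\bibitem[Liu26]{Liu26} Y. Liu, Motivic generating functions and $L$-derivatives of cohomological automorphic representations, arXiv:2611.10478.

\bibitem[Loo88]{Loo88} E. Looijenga, $L^2$-cohomology of locally symmetric varieties, Compos. Math. 67 (1988).

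\bibitem[MW95]{MW95} C. M{\oe}glin and J.-L. Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge Univ. Press, 1995.

\bibitem[Nek18]{Nek18} J. Nekov\'a\v r, Eichler-Shimura relations and semisimplicity of \'etale cohomology of quaternionic Shimura varieties, Ann. Sci. \'ENS 51 (2018).

\bibitem[PR05]{PR05} G. Pappas and M. Rapoport, Local models in the ramified case II: splitting models, Duke Math. J. 127 (2005).

\bibitem[Pin90]{Pin90} R. Pink, \emph{Arithmetical compactification of mixed Shimura varieties}, Bonner Math. Schriften 209, 1990.

\bibitem[Pin92]{Pin92} R. Pink, On $l$-adic sheaves on Shimura varieties and their higher direct images in the Baily-Borel compactification, Math. Ann. 292 (1992).

\bibitem[SS90]{SS90} L. Saper and M. Stern, $L_2$-cohomology of arithmetic varieties, Ann. of Math. 132 (1990).

\bibitem[Sch94]{Sch94} A. Scholl, Height pairings and special values of $L$-functions, in \emph{Motives}, Proc. Sympos. Pure Math. 55, 1994.

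\bibitem[SU06]{SU06} C. Skinner and E. Urban, Sur les d\'eformations $p$-adiques de certaines repr\'esentations automorphes, J. Inst. Math. Jussieu 5 (2006).

\bibitem[Sun19]{Sun19} B. Sun, Cohomologically induced distinguished representations and cohomological test vectors, Duke Math. J. 168 (2019).

\bibitem[Tub25]{Tub25} S. Tubach, On the Nori and Hodge realisations of Voevodsky motives, Compos. Math. (2025).

\bibitem[Wed00]{Wed00} T. Wedhorn, Congruence relations on some Shimura varieties, J. Reine Angew. Math. 524 (2000).

\bibitem[YZZ13]{YZZ13} X. Yuan, S.-W. Zhang and W. Zhang, \emph{The Gross-Zagier formula on Shimura curves}, Ann. of Math. Studies 184, 2013.

\bibitem[Zha97]{Zha97} S.-W. Zhang, Heights of Heegner cycles and derivatives of $L$-series, Invent. Math. 130 (1997).

\bibitem[Zha01]{Zha01} S.-W. Zhang, Heights of Heegner points on Shimura curves, Ann. of Math. 153 (2001).

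\end{thebibliography}

\end{document}
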